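\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage{xcolor,mdframed,enumitem}
\usepackage[colorlinks,allcolors=blue!50!black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}
\newmdenv[hidealllines=true,backgroundcolor=gray!20,nobreak=true,skipabove=8pt,skipbelow=8pt]{algobox}
\setlist{nosep,topsep=0.3em}

\DeclareMathOperator{\spn}{span}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\taumax}{\tau_{\max}}

\title{Tight Sample Complexity for Matroid Online Contention\\ Resolution, with Selectability Beyond $1/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

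\begin{document}
\maketitle

\begin{abstract}
Online Contention Resolution Schemes (OCRSs) are a standard route to prophet inequalities, also when the input distributions are accessible only through samples. For a matroid of rank $\rho$, Feldman, Svensson, and Zenklusen (2025) gave a $(1/4-\eps)$-selectable OCRS against the almighty adversary that uses $O(\log\rho\cdot\log^2\log\rho)$ samples, while $\Omega(\log\rho)$ samples are necessary for any constant selectability.

We close this gap and raise the selectability at the same time. With $O_\eps(\log\rho)$ samples we obtain selectability $c^*-\eps$ against the almighty adversary, where $c^*\approx 0.3178$ solves $c\,(2+\ln(1/c))=1$. To our knowledge, no constant above $1/4$ was known for this adversary even with full knowledge of the distribution. The upper bound is $1/\mathrm{e}\approx 0.3679$, and we leave the exact constant open. If the arrival order is fixed in advance but hidden from the algorithm, we obtain selectability $1/2-\eps$ with $O_\eps(\log\rho)$ samples. In that model, both the selectability and the dependence on $\rho$ are optimal.
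\end{abstract}

\section{Introduction}

A prophet inequality compares an online algorithm, which sees independent random values one at a time and must decide on each immediately, with a prophet who sees all of them at once. If one value may be kept, the algorithm can secure half of the prophet's expected reward~\cite{KS77}. Kleinberg and Weinberg~\cite{KW12} obtained the same factor when the kept set has to be independent in a matroid. Both results assume known distributions. The sample-based model of~\cite{AKW14} drops this assumption and asks how many samples can replace it.

Online Contention Resolution Schemes (OCRSs), introduced by Feldman, Svensson, and Zenklusen~\cite{FSZ21}, isolate the rounding step behind many such results. An instance consists of a matroid $M=(N,\mathcal I)$ of rank $\rho$ and a point $x$ in its matroid polytope $P_M$. Each element $e$ is \emph{active} independently with probability $x_e$, and $R(x)$ denotes the set of active elements. The elements are revealed one by one, each with its status. The scheme may accept an active element on arrival, and the accepted set must remain independent. It is \emph{$c$-selectable} if every element, conditioned on being active, is accepted with probability at least $c$.

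The achievable $c$ depends on who chooses the order. The \emph{almighty adversary} chooses it after seeing $R(x)$ and all the randomness of the scheme. The \emph{oblivious adversary} fixes it before anything is drawn, and does not disclose it. For known $x$, the scheme of~\cite{FSZ21} is $1/4$-selectable against the almighty adversary. Lee and Singla~\cite{LS18} obtained $1/2$ when both $x$ and the order are known, which is optimal already in rank one.

A \emph{sample-based} OCRS knows $M$ but not $x$, and receives independent copies of $R(x)$ instead. Fu, Lu, Tang, Wu, Wu, and Zhang~\cite{FLT24} obtained selectability $1/4-\eps$ from $O_\eps(\log^4|N|)$ samples. They also showed that constant selectability requires $\Omega(\log\rho)$ samples on some matroids of rank $\rho$, even offline. Feldman, Svensson, and Zenklusen~\cite{FSZ25} lowered the upper bound to $O_\eps(\log\rho\cdot\log^2\log\rho)$, with the same selectability and against the almighty adversary.

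Prophet inequalities have advanced considerably since then, following Singla's proof of the Matroid Secretary Conjecture~\cite{Sin26}. One sample now gives the factor $1/2$ for a fixed order~\cite{ABH26}, and a small constant against the almighty adversary~\cite{Ope26}. With known distributions, $1/2$ is possible against the almighty adversary as well~\cite{ABHM26}. These guarantees concern the total value, and they do not give the per-element guarantee of an OCRS. For sample-based contention resolution, Dughmi, Livanos, and Nuti~\cite{DLN26} recently treated uniform matroids. For general matroids, the bound of~\cite{FSZ25} is the best we know of.

Our main result improves both its sample complexity and its selectability. Let $c^*=0.31784\ldots$ be the unique solution in $(0,1)$ of
\[
  c\,\bigl(2+\ln(1/c)\bigr)=1.
\]
Running times are polynomial in $|N|$ and $1/\eps$, given an independence oracle.

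\begin{theorem}\label{thm:almighty}
For every $\eps\in(0,1)$ and every matroid of rank $\rho\ge2$, there is a polynomial-time OCRS that uses $O(\eps^{-3}\log\rho)$ samples and is $(c^*-\eps)$-selectable against the almighty adversary.
\end{theorem}

The reduction of~\cite{FLT24} turns a $c$-selectable sample-based OCRS into a $(c-\eps)$-competitive prophet inequality with $O_\eps(\log|N|)$ further samples. Hence, $O_\eps(\log|N|)$ samples give a $(c^*-\eps)$-competitive matroid prophet inequality against the almighty adversary. Against the weaker adversary, we reach the optimal selectability.

\begin{theorem}\label{thm:oblivious}
For every $\eps\in(0,1)$ and every matroid of rank $\rho\ge2$, there is a polynomial-time OCRS that uses $O(\eps^{-3}\log\rho)$ samples and is $(1/2-\eps)$-selectable against the oblivious adversary.
\end{theorem}

By the lower bound of~\cite{FLT24}, the dependence on $\rho$ is optimal in both theorems, so the sample complexity of matroid OCRSs is $\Theta(\log\rho)$. The constant $1/2$ in Theorem~\ref{thm:oblivious} cannot be improved. The constant in Theorem~\ref{thm:almighty} is, to our knowledge, the first improvement on $1/4$ even for known $x$, but we do not claim that it is optimal. The upper bound for the almighty adversary is $1/\mathrm e$~\cite{Liv22},%
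\footnote{It is stated there for greedy schemes. For arbitrary schemes, take rank one and $x\equiv1/n$. Fix the samples and coins, and let $F$ be the set of elements that would be accepted if they arrived first and were active. To hurt $e$, the adversary starts with an active element of $F\setminus\{e\}$ if there is one, and with $e$ otherwise. Averaged over $e$, the selectability is at most $\max_k\frac kn(1-\frac1n)^{k-1}$, which tends to $1/\mathrm e$.}
and we were unable to decide whether every matroid attains it.

\paragraph{Relation to earlier techniques.}
Both schemes use the chain decompositions of~\cite{FSZ21}. Admitting an element with probability inversely proportional to its availability is a familiar device from other constraints (see, e.g.,~\cite{Ala14}). Our link lemma extends the extremal set $T_\alpha$ of~\cite[Section~4]{FSZ25} by optimizing over these probabilities too, and Lemma~\ref{lem:hoeffding} is a variant of the concentration bound in that section. Randomizing the chain construction to cope with adaptivity is due to~\cite{FLT24}; we combine a random threshold with a leave-one-out argument, as in learning theory~\cite{BE02}.

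Theorem~\ref{thm:oblivious} builds on the stationary schemes of Aminian, Niazadeh, and Nuti~\cite{ANN26}, which maintain a Gibbs distribution for known $x$, and on Singla's reversible exchange of sampled and real data~\cite{Sin26}. It learns its chain by multiplicative weights~\cite{AHK12}. The potential used there parallels the balance of revenue and surplus on direct sums of minors in~\cite{KP26,MNV26,ABHM26}.

\paragraph{Outline.}
Section~\ref{sec:known} obtains selectability $c^*$ for known $x$. Section~\ref{sec:samples} presents the sample-based scheme and derives Theorem~\ref{thm:almighty} from two propositions, which are proved in Sections~\ref{sec:height} and~\ref{sec:reuse}. Section~\ref{sec:oblivious} proves Theorem~\ref{thm:oblivious}.

\section{OCRS for Known $x$ via Thinned Chains}\label{sec:known}

A loop is never active, so we assume that $M$ has none. We write $r$ and $\spn$ for the rank and span functions of $M$, and set $r(S\mid T)=r(S\cup T)-r(T)$ and $S-e=S\setminus\{e\}$. A \emph{flat} is a set equal to its span. The coordinatewise product of $q$ and $x$ is $qx$. For $w\in\mathbb R_{\ge0}^N$, let
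\begin{equation}\label{eq:rhat}
  \hat r(w)=\max_{I\in\mathcal I}w(I)=\int_0^\infty r(\{e: w_e>t\})\,dt ,
\end{equation}
where the equality expresses the optimality of the greedy algorithm. The function $\hat r$ is subadditive and positively homogeneous. It satisfies $\hat r(w)\ge\max_e w_e$, and $\hat r(w)\ge x\cdot w$ for $x\in P_M$.

We describe a spanning chain by its \emph{level function} $\ell\colon N\to\mathbb Z_{\ge0}$. Its \emph{links} are the sets $C_i=\{e:\ell(e)\ge i\}$. Let $M_\ell$ be the direct sum of the minors $(M|_{C_i})/C_{i+1}$, and let $r_\ell$ and $\spn_\ell$ be its rank and span functions. If $S_i$ denotes the set of elements of $S$ of level $i$, then $r_\ell(S)=\sum_i r(S_i\mid C_{i+1})$. Thus $r_\ell(N)=\rho$. Submodularity gives $r_\ell\le r$, so independent sets of $M_\ell$ are independent in $M$. For an element $e$ of level $i$,
\begin{equation}\label{eq:span}
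  e\in\spn_\ell(S)\iff e\in\spn(C_{i+1}\cup S_i).
\end{equation}

\begin{definition}[thinned chain, freeness]
A \emph{thinned chain} is a pair $(\ell,q)$ of a level function $\ell$ and a vector $q\in[0,1]^N$. The \emph{freeness} of an element $e$ in it is
\[
  p_e=\Pr[e\notin\spn_\ell(R(qx)-e)].
\]
\end{definition}

\begin{algobox}
\textsc{ThinnedGreedy}$(\ell,q)$:
\begin{itemize}
\item When an active element $e$ arrives, \emph{admit} it with probability $q_e$, independently.
\item Accept an admitted element if the accepted set stays independent in $M_\ell$.
\end{itemize}
\end{algobox}

\begin{observation}\label{obs:greedy}
Against the almighty adversary, \textsc{ThinnedGreedy} accepts $e$ with probability at least $q_ep_e$, conditioned on $e$ being active.
\end{observation}
\begin{proof}
The admitted set is distributed as $R(qx)$. If $e$ is admitted and is not spanned in $M_\ell$ by the other admitted elements, then it is accepted in every order. The second event is independent of the status and the coin of $e$.
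\end{proof}

The factor $1/4$ of~\cite{FSZ21} comes from taking $q\equiv1/2$ and a chain with $p_e\ge1/2$. To see how one can do better, start from $q\equiv c$ and raise $q_e$ only while $q_ep_e<c$. The expected rank of the admitted set grows at rate $x_ep_e<cx_e/q_e$ as $q_e$ is raised. So $e$ contributes at most $x_e\bigl(c+c\ln(1/c)\bigr)$ to this rank, even if $q_e$ reaches $1$. The next lemma turns this accounting into a single minimization.

\begin{lemma}\label{lem:link}
Let $x\in P_M$, let $c\in(0,1)$, and let $C$ be a flat. There are a flat $D\subseteq C$ and a vector $q\in[c,1]^C$ such that the following holds, where $R$ contains each $e\in C$ independently with probability $q_ex_e$.
\begin{enumerate}[label=(\roman*)]
\item $(1-c)\,r(D)\le c\,(1+\ln(1/c))\,r(C)$.
\item $\E[r(Q\mid D\cup R)]\ge c\,r(Q\mid D)$ for every $Q\subseteq C$.
\item $q_e\Pr[e\notin\spn(D\cup(R-e))]\ge c$ for every $e\in C\setminus D$.
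\end{enumerate}
\end{lemma}
\begin{proof}
Among all $D\subseteq C$ and $q\in[c,1]^C$, choose a minimizer of
\[
  U(D,q)=\E[r(D\cup R)]-c\,r(D)+c\sum_{e\in C}x_e\ln(1/q_e).
\]
The value does not change if we replace $D$ by its span, or set $q_e=1$ when $x_e=0$, so we do both. Since $r(R)\le|R|$ and $x(C)\le r(C)$,
\[
  (1-c)\,r(D)\le U(D,q)\le U(\emptyset,c\one)\le c\,x(C)+c\,x(C)\ln(1/c)\le c\,(1+\ln(1/c))\,r(C),
\]
which is (i). Property (ii) is the inequality $U(D\cup Q,q)\ge U(D,q)$.

For (iii), let $p=\Pr[e\notin\spn(D\cup(R-e))]$. If $q_e<1$, then $x_e>0$ and $\partial U/\partial q_e=x_ep-cx_e/q_e$ is nonnegative, so $q_ep\ge c$. If $q_e=1$, apply (ii) with $Q=\{e\}$. As $D$ is a flat, this gives $p\ge\Pr[e\notin\spn(D\cup R)]\ge c$.
\end{proof}

The definition of $c^*$ is what makes $D$ smaller than $C$ for $c<c^*$. Iterating the lemma gives the following.

\begin{theorem}\label{thm:known}
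Let $x\in P_M$, $\delta\in(0,c^*)$, $c=c^*-\delta$, and $H=\lceil\delta^{-1}\ln(2\rho)\rceil$. There is a thinned chain $(\ell,q)$ whose links are flats, whose levels are less than $H$, and which satisfies
\begin{enumerate}[label=(\alph*)]
\item $q_ep_e\ge c$ for every $e\in N$, and
\item $\E[r_\ell(Q\mid R(qx))]\ge c\,r_\ell(Q)$ for every $Q\subseteq N$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $C_0=N$. Given $C_i$, apply Lemma~\ref{lem:link} to it, let $C_{i+1}=D$, and keep the values of $q$ on $C_i\setminus C_{i+1}$. The function $f(t)=t(2+\ln(1/t))$ has derivative at least $1$ on $(0,1]$, so $f(c)\le1-\delta$. By (i),
\[
  r(C_{i+1})\le\frac{f(c)-c}{1-c}\,r(C_i)\le(1-\delta)\,r(C_i).
\]
Hence $r(C_H)\le1/2$, and so $C_H=\emptyset$. By~\eqref{eq:span}, property (a) is (iii). Property (b) follows by summing (ii) over the levels.
\end{proof}

Property (a) and Observation~\ref{obs:greedy} give selectability $c^*-\delta$ for known $x$. There are only finitely many matroids $M_\ell$, so a compactness argument as $\delta\to0$ gives $c^*$ itself. Property (b) will be needed for samples.

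\section{OCRS with Samples in Place of $x$}\label{sec:samples}

The scheme of~\cite{FSZ25} draws fresh samples for each link. An element may have to be carried through $\Theta(\log\rho)$ links, so each decision about it must be correct with probability $1-o(1)$. This is the source of the $\log\log\rho$ factors. We instead fit the whole thinned chain to one set of samples.

Two things then need proof. First, the fitted chain must be short. We show this by comparing it with the chain of Theorem~\ref{thm:known}, which the algorithm never computes. Second, the fitted chain must perform on fresh data as it does on the samples. Our procedure is monotone, and so deleting a sample changes its output by no more than raising its threshold by one does. In a short chain, a given element is affected by only a few such raises. A random threshold is likely to avoid them.

\subsection{Procedure for Fitting a Chain}

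Fix an integer $K\ge20$, and let
\[
  H=\lceil K\ln(2\rho)\rceil,\qquad W=2HK,\qquad s=KW,\qquad \taumax=\lfloor(c^*-3/K)\,s\rfloor .
\]
A \emph{state} is a vector $z\in\{0,\dots,HK\}^N$. It encodes the thinned chain
\[
  \ell_z(e)=\lfloor z_e/K\rfloor,\qquad q_z(e)=\frac{1+(z_e\bmod K)}{K}.
\]
Thus, increasing $z_e$ raises the admission probability of $e$ until it equals $1$, and then moves $e$ to the next level.

A \emph{labeled sample} $a$ is obtained from a copy of $R(x)$ by giving each active element an independent uniform label $a_e\in\{0,\dots,K-1\}$, and each inactive element the label $a_e=K$. The set $A(z,a)=\{e:a_e\le z_e\bmod K\}$ is then distributed as $R(q_zx)$. We call $e$ \emph{free in $(z,a)$} if $e\notin\spn_{\ell_z}(A(z,a)-e)$, and define its \emph{gain} as
\[
  g_e(z,a)=q_z(e)\cdot\one[\text{$e$ is free in $(z,a)$}]\in[0,1].
\]
The gain does not depend on $a_e$. For fixed $z$, its expectation is the bound $q_ep_e$ of Observation~\ref{obs:greedy}.

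\begin{observation}\label{obs:monotone}
Let $z\le z'$ and $\ell_z(e)=\ell_{z'}(e)$. If $e$ is free in $(z',a)$, then it is free in $(z,a)$.
\end{observation}
\begin{proof}
By~\eqref{eq:span}, an element $e$ of level $i$ is free in $(z,a)$ if and only if it is not spanned in $M$ by $\{f\ne e: z_f\ge iK+a_f\}$. This set grows with $z$.
\end{proof}

The following procedure takes labeled samples $(a^j)_{j\in J}$ and a threshold $\tau$.

\begin{algobox}
\textsc{FitChain}$(J,\tau)$:
\begin{enumerate}
\item Let $z=0$.
\item While some $e$ has $z_e<HK$ and $\sum_{j\in J}g_e(z,a^j)<\tau$, increase $z_e$ by one.
\item Return $z$. We denote it by $z(J,\tau)$.
\end{enumerate}
\end{algobox}

The loop runs at most $|N|HK$ times. Call a state $z$ \emph{$(J,\tau)$-stable} if every $e$ satisfies $z_e=HK$ or $\sum_{j\in J}g_e(z,a^j)\ge\tau$.

\begin{lemma}\label{lem:least}
The state $z(J,\tau)$ is $(J,\tau)$-stable, and $z(J,\tau)\le z'$ for every $(J,\tau)$-stable state $z'$. In particular, it does not depend on the choices made in the loop.
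\end{lemma}
\begin{proof}
Stability is the stopping condition. We show that $z\le z'$ throughout the loop. Suppose that $z\le z'$ and $z_e=z'_e<HK$. By Observation~\ref{obs:monotone}, $\sum_jg_e(z,a^j)\ge\sum_jg_e(z',a^j)\ge\tau$, so $z_e$ is not increased.
\end{proof}

\subsection{The Scheme and Its Guarantee}

\begin{algobox}
\textsc{SampledOcrs}:
\begin{enumerate}
\item Draw $s-1$ labeled samples $a^1,\dots,a^{s-1}$.
\item Choose $\tau$ uniformly from $\mathcal T=\{\taumax-W,\dots,\taumax-1\}$.
\item Compute $z=z(\{1,\dots,s-1\},\tau)$, and run \textsc{ThinnedGreedy}$(\ell_z,q_z)$.
\end{enumerate}
\end{algobox}

For the analysis, let $a^0$ be one more independent labeled sample, and from now on let $J=\{0,\dots,s-1\}$. The first proposition says that the fitted chain is unlikely to reach the cap $HK$.

\begin{restatable}{proposition}{propHeight}\label{prop:height}
With probability at least $1-1/K$, we have $z_e(J,\taumax)<HK$ for all $e\in N$.
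\end{restatable}

The second proposition is deterministic. It says that an element below the cap does well, on average, on a sample that was left out of the fit.

\begin{restatable}{proposition}{propReuse}\label{prop:reuse}
Fix any labeled samples $(a^j)_{j\in J}$ and an element $e$ with $z_e(J,\taumax)<HK$. Then
\[
  \frac1{Ws}\sum_{\tau\in\mathcal T}\sum_{j\in J}g_e\bigl(z(J-j,\tau),a^j\bigr)\ge c^*-\frac5K .
\]
\end{restatable}

\begin{proof}[Proof of Theorem~\ref{thm:almighty}]
Let $K=\max\{20,\lceil6/\eps\rceil\}$, so that $s=O(\eps^{-3}\log\rho)$. By Observation~\ref{obs:greedy}, applied for each outcome of $z$, an active element $e$ is accepted with probability at least $\E[g_e(z(J-0,\tau),a^0)]$. The samples are exchangeable, and $z(\cdot,\tau)$ is a symmetric function of them by Lemma~\ref{lem:least}. Therefore,
\begin{align*}
  \E\bigl[g_e(z(J-0,\tau),a^0)\bigr]
  &=\E\Bigl[\frac1{Ws}\sum_{\tau\in\mathcal T}\sum_{j\in J}g_e\bigl(z(J-j,\tau),a^j\bigr)\Bigr]\\
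  &\ge\Bigl(1-\frac1K\Bigr)\Bigl(c^*-\frac5K\Bigr)\ge c^*-\eps,
\end{align*}
where we used the two propositions and the nonnegativity of the gains.
\end{proof}

\section{Bounding the Length of the Chain}\label{sec:height}

This section proves the first proposition.

\propHeight*

By Lemma~\ref{lem:least}, it suffices to exhibit one stable state that stays below the cap. The chain of Theorem~\ref{thm:known} is the natural candidate, but a union bound over all elements would cost $\log|N|$ samples. We therefore use a union bound only for the elements that occur in some sample. The remaining elements can be admitted with probability $1$ without changing any sample, and the following lemma handles all of them at once.

\begin{lemma}\label{lem:hoeffding}
Consider a loopless matroid of rank $\rho$ with rank function $r$, and let $c,\delta\in(0,1)$. Let $A^1,\dots,A^s$ be independent random sets with $\E[r(Q\mid A^j)]\ge c\,r(Q)$ for all $Q$ and $j$. With probability at least $1-\rho\exp(-2\delta^2s)$, every element lies outside $\spn(A^j)$ for at least $(c-\delta)s$ indices $j$.
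\end{lemma}
\begin{proof}
Let $Y^j=\spn(A^j)$. Submodularity gives $r(Q\cap Y^j)\le r(Q)-r(Q\mid A^j)$, and hence $\E[r(Q\cap Y^j)]\le(1-c)\,r(Q)$. Applying this to the level sets in~\eqref{eq:rhat} shows that
\[
  \E[\hat r(w\one_{Y^j})]\le(1-c)\,\hat r(w)\qquad\text{for every fixed $w\ge0$.}
\]
Let $\lambda=4\delta$ and $\beta=\exp(\lambda)$. Let $h^j_e$ be the number of sets among $Y^1,\dots,Y^j$ that contain $e$, and put $w^j_e=\beta^{h^j_e}$. Then $w^j=w^{j-1}+(\beta-1)\,w^{j-1}\one_{Y^j}$, and $Y^j$ is independent of $w^{j-1}$. By subadditivity of $\hat r$ and Hoeffding's lemma,
\[
  \E[\hat r(w^s)]\le\rho\,\bigl(c+(1-c)\beta\bigr)^s\le\rho\exp\bigl(s\,((1-c)\lambda+\lambda^2/8)\bigr).
\]
If $h^s_e\ge(1-c+\delta)s$ for some $e$, then $\hat r(w^s)\ge\exp(\lambda(1-c+\delta)s)$. By Markov's inequality, this has probability at most $\rho\exp(s(\lambda^2/8-\lambda\delta))=\rho\exp(-2\delta^2s)$.
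\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:height}]
Let $\delta=1/K$ and $c=c^*-\delta$, and take $(\ell,q)$ from Theorem~\ref{thm:known}. Round each $q_e$ down to a multiple of $1/K$. The result is positive because $q_e\ge c\ge1/K$. The rounded chain is encoded by a state $\bar z$ with all entries less than $HK$, and $\bar z$ does not depend on the samples. Rounding down makes the admitted set stochastically smaller. It therefore preserves property (b) and does not decrease any freeness. By (a),
\[
  \E[g_e(\bar z,a^j)]\ge(q_e-\delta)\,p_e\ge c-\delta .
\]

Let $X$ be the set of elements that are active in at least one of the $s$ samples. Consider the following two events.
\begin{itemize}
\item $\mathcal E_1$: every $e\in X$ satisfies $\sum_{j\in J}g_e(\bar z,a^j)\ge(c-2\delta)s$.
\item $\mathcal E_2$: every $e\in N$ is free in $(\bar z,a^j)$ for at least $(c-\delta)s$ indices $j$.
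\end{itemize}
For a fixed $e$, the inequality in $\mathcal E_1$ fails with probability at most $\exp(-2\delta^2s)$, by Hoeffding's inequality. It involves only the labels of other elements, so it is independent of the event $e\in X$, which has probability at most $sx_e$. Since $x(N)\le\rho$, the event $\mathcal E_1$ fails with probability at most $s\rho\exp(-2\delta^2s)$.

The links are flats, so $M_\ell$ is loopless. By (b), Lemma~\ref{lem:hoeffding} applies to $M_\ell$ and the sets $A(\bar z,a^j)$. An element outside $\spn_\ell(A(\bar z,a^j))$ is free in $(\bar z,a^j)$, so $\mathcal E_2$ fails with probability at most $\rho\exp(-2\delta^2s)$.

We have $2\delta^2s=4H$, $\rho\le\exp(H)$, $K\le2H$, and $H\ge2$. The total failure probability is thus at most
\[
  (s+1)\,\rho\exp(-4H)\le3HK^2\exp(-3H)\le\frac{24H^4\exp(-3H)}{K}\le\frac1K .
\]

Suppose that both events hold. Obtain $z'$ from $\bar z$ by raising the admission probability of each $e\notin X$ to $1$, keeping its level. This changes neither the levels nor the sets $A(\cdot,a^j)$, so the same elements are free in each sample. In state $z'$, every element has total gain at least $(c-2\delta)s\ge\taumax$. This follows from $\mathcal E_1$ for $e\in X$, and from $\mathcal E_2$ for $e\notin X$. Hence $z'$ is $(J,\taumax)$-stable. Its entries are less than $HK$, and Lemma~\ref{lem:least} completes the proof.
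\end{proof}

\section{Bounding the Loss from Reusing Samples}\label{sec:reuse}

We turn to the second proposition.

\propReuse*

Write $z^\tau=z(J,\tau)$. The output with one sample left out lies between two consecutive outputs on all samples.

\begin{lemma}\label{lem:sandwich}
For every $j\in J$ and every $\tau$, we have $z^\tau\le z(J-j,\tau)\le z^{\tau+1}$.
\end{lemma}
\begin{proof}
Gains are nonnegative, so $z(J-j,\tau)$ is $(J,\tau)$-stable. Gains are at most $1$, so $z^{\tau+1}$ is $(J-j,\tau)$-stable. Both inequalities now follow from Lemma~\ref{lem:least}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reuse}]
For $\tau\in\mathcal T$, let
\[
  \Delta_\tau=\bigl(\ell_{z^{\tau+1}}(e)-\ell_{z^\tau}(e)\bigr)+\frac{z^{\tau+1}_e-z^\tau_e}{K}.
\]
Both terms are nonnegative by Lemma~\ref{lem:sandwich}, and each telescopes to at most $H$. So $\sum_{\tau\in\mathcal T}\Delta_\tau\le2H$. We claim that, for every $j\in J$,
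\begin{equation}\label{eq:loo}
  g_e\bigl(z(J-j,\tau),a^j\bigr)\ge g_e(z^{\tau+1},a^j)-\Delta_\tau .
\end{equation}
If $e$ has different levels in $z^\tau$ and $z^{\tau+1}$, then $\Delta_\tau\ge1$ and the claim is trivial. Otherwise, Lemma~\ref{lem:sandwich} shows that $e$ has this same level in $z(J-j,\tau)$, and that its admission probability there is at least $q_{z^{\tau+1}}(e)-\Delta_\tau$. By Observation~\ref{obs:monotone}, $e$ is free in $(z(J-j,\tau),a^j)$ whenever it is free in $(z^{\tau+1},a^j)$. This proves~\eqref{eq:loo}.

Since $z^{\tau+1}_e\le z_e^{\taumax}<HK$, stability of $z^{\tau+1}$ gives
\[
  \sum_{j\in J}g_e(z^{\tau+1},a^j)\ge\tau+1\ge\taumax-W+1\ge(c^*-4/K)\,s .
\]
Averaging~\eqref{eq:loo} over $j$ and $\tau$ yields the lower bound $c^*-4/K-2H/W=c^*-5/K$.
\end{proof}

\section{Reaching $1/2$ Against the Oblivious Adversary}\label{sec:oblivious}

We now prove Theorem~\ref{thm:oblivious}. We first give a selection rule for a fixed chain whose guarantee is the same for every order. We then learn a chain on which this rule serves each element half of the time. Unlike the scheme above, this rule also acts when an inactive element is revealed. In this section, $K\ge3$ is an integer.

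\subsection{Selection Rule for a Single Chain}

Fix a level function $\ell$. We record $K$ samples as a set $X\subseteq N\times[K]$, where $(e,j)\in X$ if $e$ is active in the $j$-th sample. Let $P$ be the law of $X$. Let $\mathcal I(X)$ consist of the sets $S\subseteq X$ whose first coordinates are distinct and form an independent set of $M_\ell$. We denote this independent set by $\bar S$. Finally, define
\[
  Z(X)=\sum_{S\in\mathcal I(X)}K^{-|S|},\qquad \pi(X,S)=P(X)\,\frac{K^{-|S|}}{Z(X)}\quad\text{for $S\in\mathcal I(X)$.}
\]
Drawing from $\pi$ takes $K$ samples and no knowledge of $x$.

\begin{algobox}
\textsc{StationaryRule}$(\ell)$: Draw $(X,S)$ from $\pi$. When an element $e$ is revealed:
\begin{itemize}
\item If $(e,j)\in S$ for some $j$, remove $(e,j)$ from $S$. If $e$ is inactive, remove $(e,j)$ from $X$ too.
\item Otherwise, if $e$ is active and $e\notin\spn_\ell(\bar S)$, choose $j\in[K]$ uniformly and let $X'=X\cup\{(e,j)\}$. With probability $Z(X)/Z(X')$, move to $(X',S\cup\{(e,j)\})$ and accept $e$.
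\end{itemize}
\end{algobox}

Each element is revealed once, so accepted elements stay in $\bar S$ and form an independent set.

\begin{lemma}\label{lem:stationary}
Let $y_e=\Pr_\pi[e\in\spn_\ell(\bar S)]$. For every fixed order and every $e\in N$,
\begin{enumerate}[label=(\roman*)]
\item conditioned on being active, $e$ is accepted with probability at least $\frac K{K+1}(1-y_e)$, and
\item $\Pr_\pi[e\in\bar S]\le x_e(1-y_e)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The order is fixed, so the status of $e$ is independent of the pair $(X,S)$ at its arrival. We check that the update for $e$ is reversible with respect to $\pi$. Its only moves are between pairs $(X,S)$ and $(X',S')$, where $(e,j)\in S'\in\mathcal I(X')$, $S=S'\setminus\{(e,j)\}$, and $X$ is either $X'$ or $X'\setminus\{(e,j)\}$. The move to $(X',S')$ has probability $x_eZ(X)/(KZ(X'))$. The move back has probability $b$, where $b=x_e$ if $X=X'$ and $b=1-x_e$ otherwise. In both cases $P(X)\,x_e=P(X')\,b$, and therefore
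\[
  \pi(X,S)\cdot\frac{x_eZ(X)}{KZ(X')}=P(X)\,x_e\,\frac{K^{-|S'|}}{Z(X')}=\pi(X',S')\cdot b .
\]
Thus the current pair has law $\pi$ before and after every arrival.

Removing $(e,j)$ from a member of $\mathcal I(X')$ gives a member of $\mathcal I(X)$. Hence $Z(X)\le Z(X')\le(1+1/K)\,Z(X)$, which proves (i). After the update, $e\in\bar S$ holds exactly when $e$ was accepted. This requires $e$ to be active and outside the earlier $\spn_\ell(\bar S)$, which proves (ii).
\end{proof}

\subsection{Learning the Chain}

The level of an element will be the number of earlier rounds in which it was spanned.

\begin{algobox}
\textsc{LearnChain}$(T)$:
\begin{enumerate}
\item Let $\ell_0=0$.
\item For $t=0,\dots,T-1$, use $K$ fresh samples to draw $(X,S)$ from the law $\pi$ associated with $\ell_t$. Let $Y=\spn_{\ell_t}(\bar S)$ and $\ell_{t+1}=\ell_t+\one_Y$.
\item Return $\ell_t$ for a uniformly random $t\in\{0,\dots,T-1\}$.
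\end{enumerate}
\end{algobox}

\begin{proposition}\label{prop:learn}
Every $e\in N$ satisfies $\E[\ell_T(e)]/T\le\frac12+\sqrt{\ln(2\rho)/(2T)}$.
\end{proposition}
\begin{proof}
Let $\beta=\exp(\lambda)$ with $\lambda>0$. Define $w^t_e=\beta^{\ell_t(e)}$ and the potential
\[
  \Psi_t=\hat r(w^t)+x\cdot w^t .
\]
Condition on $\ell_t$, let $C_i$ be its links, and let $y_e=\Pr[e\in Y]$. By~\eqref{eq:rhat},
\[
  \hat r(w^t)=\rho+(\beta-1)\sum_{i\ge0}\beta^i\,r(C_{i+1}).
\]
The elements that join $C_{i+1}$ in this round are those of level $i$ in $Y$. By~\eqref{eq:span}, they are spanned by $C_{i+1}\cup\bar S_i$. So $r(C_{i+1})$ grows by at most $|\bar S_i|$, and $\hat r(w^{t+1})\le\hat r(w^t)+(\beta-1)\,w^t(\bar S)$. Using Lemma~\ref{lem:stationary}(ii) for this term, we get
\begin{align*}
  \E[\Psi_{t+1}\mid\ell_t]-\Psi_t
  &\le(\beta-1)\sum_ew^t_ex_e(1-y_e)+(\beta-1)\sum_ew^t_ex_ey_e\\
  &=(\beta-1)\,x\cdot w^t\le\frac{\beta-1}2\,\Psi_t ,
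\end{align*}
where the last step uses $x\cdot w^t\le\hat r(w^t)$. Since $\Psi_0\le2\rho$, Hoeffding's lemma gives
\[
  \E[\Psi_T]\le2\rho\Bigl(\frac{1+\beta}2\Bigr)^T\le2\rho\exp\bigl(T(\lambda/2+\lambda^2/8)\bigr).
\]
As $\beta^{\ell_T(e)}\le\Psi_T$, Jensen's inequality yields $\lambda\,\E[\ell_T(e)]\le\ln(2\rho)+T(\lambda/2+\lambda^2/8)$. The claim follows by taking $\lambda=\sqrt{8\ln(2\rho)/T}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oblivious}]
Let $K=\lceil3/\eps\rceil$ and $T=\lceil K^2\ln(2\rho)\rceil$. Run \textsc{StationaryRule}, with fresh samples, on the output of \textsc{LearnChain}$(T)$. This takes $K(T+1)=O(\eps^{-3}\log\rho)$ samples. For the returned chain, the expectation of $y_e$ equals $\E[\ell_T(e)]/T$, which is at most $1/2+1/K$ by Proposition~\ref{prop:learn}. By Lemma~\ref{lem:stationary}(i), the selectability is at least
\[
  \frac K{K+1}\Bigl(\frac12-\frac1K\Bigr)\ge\frac12-\frac2K .
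\]

It remains to implement the draws efficiently. Given an independence oracle, one can sample a basis of a matroid within total variation distance $\eta$ of uniform. One can also count the bases up to a factor $1\pm\eta$, with failure probability $\eta$. Both take time polynomial in $1/\eta$ and the size of the matroid~\cite{ALOV19}. The family $\mathcal I(X)$ is a matroid, so applying these results to its truncations lets us draw $S$ given $X$ within distance $\eta$ in polynomial time. For $X'\ne X$, the ratio $Z(X)/Z(X')$ is the probability that such a draw for $X'$ avoids $(e,j)$, so one draw implements the coin.

The scheme makes at most $d=T+|N|+1$ draws. Take $\eta=1/(Kd)$. For every outcome of the samples and of $R(x)$, the implementation can then be coupled with the exact scheme so that they agree with probability at least $1-1/K$. Its selectability is at least $1/2-3/K\ge1/2-\eps$.
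\end{proof}

\begin{remark}
The proof of Proposition~\ref{prop:learn} uses only that $Y\subseteq\spn_{\ell_t}(\bar S)$ and $\Pr[e\in\bar S]\le x_e\Pr[e\notin Y]$. If the order is known, one sample per round achieves this. Let $\bar S$ be the set that the greedy algorithm for $M_{\ell_t}$ selects from the sample in that order, and let $Y$ consist of the elements spanned at their turn. The greedy algorithm on the returned chain is then $(1/2-\eps)$-selectable with $\lceil\ln(2\rho)/(2\eps^2)\rceil$ samples.
\end{remark}

\end{document}
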